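\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sp}{Sp}

\title[The critical integrability for Fourier series in UMD spaces]{The critical integrability for Fourier series with values in UMD spaces with application to periodic Fourier multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

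\begin{document}

\begin{abstract}
We determine the critical logarithmic exponent in Carleson's theorem for the class of UMD spaces. For every $\gamma<1$ we construct a UMD space $X$ and a function in $L(\log L)^\gamma(\T;X)$ whose Fourier series diverges at every point. Conversely, for every UMD space $X$, the Fourier series of each function in $L\log L\log\log\log L(\T;X)$ converges almost everywhere. Divergence was known for $\gamma<1/2$, and convergence in general UMD spaces was known in $L^p$, $p>1$.

The examples come from a factorization of sparse random parts of the Fourier matrix through UMD spaces. We apply the results to the series which represent periodic Fourier multipliers on Banach function spaces.
\end{abstract}

\maketitle

\section{Introduction}

Linear evolution equations with periodic conditions are solved by Fourier series. If $m$ is the operator-valued symbol of the solution operator, then the solution is
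\[
m(\Delta)f=\sum_{k\in\ZZ}e_k\otimes m(k)\hat f(k),
\]
and multiplier theorems in UMD spaces, starting with \cite{ArBu02}, describe the norms in which this series is meaningful. Kr\'ol and Sarnowski \cite{KrSa23} extended such theorems to Banach function spaces $\Phi$ for which the maximal operator is bounded on $\Phi$ and on $\Phi'$. In that setting they also obtained convergence almost everywhere, provided that the sum lies in $\Phi(\T;Y)$ and $Y$ is a UMD Banach function space; see \cite[Corollary 5.2]{KrSa23}. As they observe, the admissible spaces $\Phi$ fill up exactly $\bigcup_{p>1}L^p$. Thus there are two restrictions, one on the target space and one on the integrability, and each has its own literature.

The first line of research starts with Rubio de Francia \cite{RdF86}, who proved the Carleson--Hunt theorem for UMD lattices and asked about arbitrary UMD spaces. Hyt\"onen and Lacey \cite{HyLa13} treated interpolation spaces between a UMD space and a Hilbert space; see also \cite{AmUr20}, and \cite{PaSoXu13} for a growth estimate valid in all UMD spaces. Very recently the question has been answered affirmatively for all $p>1$, in \cite{CJOW26} for Walsh series and in \cite{CarUMD26} for trigonometric series.

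The second line concerns scalar functions close to $L^1$. After the example of Kolmogorov \cite{Ko23} and the theorems of Carleson \cite{Ca66} and Hunt \cite{Hu68}, convergence was proved in $L\log L\log\log L$ by Sj\"olin \cite{Sj69}, in $L\log L\log\log\log L$ by Antonov \cite{An96}, and recently in $L\log L$ in \cite{OA26}. The strongest divergence theorem known to us is that of Konyagin \cite{Kon00}, which covers $L(\log L)^\gamma$ for $\gamma<1/2$. Hence the critical value of $\gamma$ for scalar functions is only known to lie in $[1/2,1]$.

In this article we show that \emph{for the class of UMD spaces the critical value is exactly $1$}. The main result, Theorem \ref{divergence}, provides for each $\gamma<1$ a UMD space $X$ and a function in $L(\log L)^\gamma(\T;X)$ whose Fourier series diverges everywhere. It also shows that the exponent in the classical bound $o(\log n)$ for partial sums of integrable functions cannot be lowered in this class. Theorem \ref{convergence} is the matching positive result: Antonov's theorem holds in every UMD space. In particular, no argument which applies to all UMD spaces can lower the power of the logarithm in the scalar theorems above. We do not decide the case $\gamma=1$ for general UMD spaces, and we obtain nothing new for scalar functions.

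Let us describe the strategy. Kolmogorov takes $N$ point masses and chooses a frequency which aligns their phases, so that a partial sum has size $\log N$. Such a frequency is exponentially large in $N$. For vector-valued masses one can let a linear functional align the phases, and keep the frequencies polynomial in $N$. This requires that the matrix of the phases factor through a UMD space with norm much smaller than $\log N$. For the full Fourier matrix this is excluded by Bourgain's Hausdorff--Young inequality. We show that it does happen for a sparse random part of that matrix; see Proposition \ref{random} and Theorem \ref{factorization}.

The positive result rests on a covering theorem for large local Fourier coefficients, Theorem \ref{covering}. It plays the role of the tile-type condition of \cite{HyLa13} and of the single tile packing property established in \cite{CarUMD26}. We prove directly the form which we need, and we use neither \cite{CarUMD26} nor \cite{OA26}.

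Sections \ref{sec spreading}--\ref{sec divergence} contain the construction, and Section \ref{sec convergence}, which is independent of them, contains the convergence theorem. In Section \ref{sec app} we return to multipliers.

\section{Auxiliary results}

\subsection{Function spaces}
All Banach spaces are complex, and $\T=\R/2\pi\ZZ$ carries the normalized Lebesgue measure. We write $|x|$ or $|x|_X$ for the norm of $x\in X$, and $|v|_s$ for the $\ell^s$-norm of $v\in\C^N$. Let $e_\xi(t):=e^{i\xi t}$ and
\[
S_nf:=\sum_{|k|\le n}e_k\otimes\hat f(k),\qquad S^*f:=\sup_{n\ge0}|S_nf|_X\qquad(f\in L^1(\T;X)).
\]
The spaces $L(\log L)^\gamma(\T;X)$ and $L\log L\log_3L(\T;X)$ are defined by the integrability of
\[
|f|\log^\gamma(e+|f|)\qquad\text{and}\qquad |f|\log(e+|f|)\log\log\log(e^{e^e}+|f|),
\]
respectively. For $\|g\|_{1,\infty}:=\sup_{t>0}t\,|\{|g|>t\}|$ we have, by \cite{Ka81},
\begin{equation}\label{logconvex}
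\Big\|\sum_{k\ge0}|g_k|\Big\|_{1,\infty}\le C\sum_{k\ge0}\log(k+2)\|g_k\|_{1,\infty}.
\end{equation}

\subsection{Preliminary results on UMD spaces}
By a \emph{martingale transform} we mean an operator $T=\sum_{t=1}^n\epsilon_t(\E_t-\E_{t-1})$ on functions on $\{-1,1\}^n$, where $\epsilon_t=\pm1$ and $\E_t$ is the conditional expectation given the first $t$ coordinates. Let $\beta_{p,X}$ be the supremum of the norms of these operators on $L^p(X)$, $1<p<\infty$. We use the following facts; see \cite{HNVW16} for the background.

\begin{itemize}
\item[(U1)] $X$ is a UMD space if and only if $\beta_{2,X}<\infty$. In this case the Haar decomposition of $L^p(\R;X)$ is unconditional for all $1<p<\infty$. The $\ell^2$-sum of spaces $X_\nu$ with $\sup_\nu\beta_{2,X_\nu}<\infty$ is a UMD space.
\item[(U2)] $\beta_{p,\ell^s}\le C_p\max(s,s')$ for $1<s<\infty$. Consequently, $\beta_{2,\ell^1_N}$ and $\beta_{2,\ell^\infty_N}$ are at most $C\log N$ for $N\ge2$.
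\item[(U3)] A UMD space $X$ is reflexive, and there is $q\in[2,\infty)$ such that $X$ has cotype $q$ and the Fourier transform is bounded from $L^{q'}(\R;X)$ to $L^q(\R;X)$; see \cite{Bo88}.
\item[(U4)] A UMD space $X$ has an equivalent norm such that, for some $\rho\in(1,2]$, the function $\phi(u):=|u|^\rho/\rho$ on $X^*$ satisfies $\phi(u+v)+\phi(u-v)\le2\phi(u)+C|v|^\rho$; see \cite{Pi75}.
\end{itemize}

The next criterion is the good-$\lambda$ argument of Burkholder \cite{Bu81}.

\begin{lemma}\label{criterion}
Let $C_0\ge1$. Suppose that $\E|TF|_X\le C_0$ for every martingale transform $T$ and every $F$ with $|F|_X\le1$. Then $\beta_{2,X}\le CC_0$.
\end{lemma}

\begin{proof}
Let $F$ be arbitrary, $G:=TF$, $F_t:=\E_tF$ and $G_t:=\E_tG$, and let stars denote maximal functions. Fix $s>0$ and $0<\delta<1/4$. Let $\tau$ be the first $t$ with $|G_t|>s$. Let $\sigma$ be the first $t$ with $|F_t|>\delta s$ or $|F_{t+1}-F_t|>2\delta s$; this is a stopping time because the filtration is dyadic. The function $H:=F_\sigma-F_{\tau\wedge\sigma}$ is bounded by $4\delta s$. The hypothesis, applied on each atom of the sets $\{\tau=t\}$, gives $\E|TH|\le4C_0\delta s\,\PP(G^*>s)$. If $G^*>2s$ and $F^*\le\delta s$, then $(TH)^*>s/2$. By Doob's inequality,
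\[
\PP(G^*>2s,\ F^*\le\delta s)\le8C_0\delta\,\PP(G^*>s).
\]
Take $\delta=1/(64C_0)$ and integrate against $s\ud s$.
\end{proof}

\section{Spreading matrices}\label{sec spreading}

In Sections \ref{sec spreading}--\ref{sec divergence} the integer $N$ exceeds a large absolute constant, and $\Lambda:=\log N$.

\subsection{The spreading condition}
We call an $N\times N$ matrix $A=(a_{kj})$ with $|a_{kj}|\le1$ \emph{spreading} if for all $0<\eta\le1/\Lambda$ and $v\in\C^N$
\begin{equation}\label{spreading}
|v|_1\le1,\quad |v|_\infty\le\eta^8\qquad\Longrightarrow\qquad\#\{k:|(Av)_k|>\eta\}\le\eta^{-8}.
\end{equation}

\begin{lemma}\label{splitting}
Let $A$ be spreading, $n\ge\Lambda^8$, $|v|_1\le\varrho$ and $|v|_\infty\le\varrho/n$. Then $Av=b+w$, where
\[
|b|_\infty\le\varrho\,n^{-1/8},\qquad|w|_\infty\le\varrho,\qquad|w|_{16}\le\Lambda\varrho.
\]
\end{lemma}

\begin{proof}
Let $\varrho=1$, so that $|Av|_\infty\le1$. Let $w$ consist of those coordinates of $Av$ whose modulus exceeds $n^{-1/8}$. By \eqref{spreading}, the number of coordinates of $w$ with modulus exceeding $\eta$ is at most $\eta^{-8}$ for $\eta\le1/\Lambda$, and at most $\Lambda^8$ for larger $\eta$. Hence $|w|_{16}^{16}\le2+\Lambda^8$.
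\end{proof}

\subsection{Random parts of the Fourier matrix}
The following result is of the restricted isometry type. As in \cite{RuVe08}, the entropy estimate in its proof comes from Maurey's empirical method.

\begin{proposition}\label{random}
Let $D:=N^{16}$. There are integers $y_j\in[(j-1)D/N,\,jD/N)$, $1\le j\le N$, such that the matrix
\[
a_{kj}:=\begin{cases}e^{2\pi iy_ky_j/D}&\text{if } k-j\equiv d \pmod N \text{ for some } 2\le d\le N/4,\\ 0&\text{otherwise}\end{cases}
\]
is spreading.
\end{proposition}

\begin{proof}
For $\mu:\ZZ/D\ZZ\to\C$ put $\hat\mu(\xi):=\sum_y\mu(y)e^{2\pi i\xi y/D}$ and $\Sp_\eta\mu:=\{\xi:|\hat\mu(\xi)|>\eta\}$.

\emph{Step 1.} We choose the $y_j$ so that, for every $\eta\in[N^{-3},1]$ which is a power of $2$,
\begin{equation}\label{evasive}
|\mu|_1\le1,\quad\#\Sp_{\eta/2}\mu\le D^{3/4}\qquad\Longrightarrow\qquad\#\{j:y_j\in\Sp_\eta\mu\}\le C\eta^{-2}\Lambda.
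\end{equation}
Such a $\mu$ is a convex combination of the $4D$ functions $2\omega\delta_z$, where $\omega\in\{\pm1,\pm i\}$. Sample $n:=\lceil C\eta^{-2}\Lambda\rceil$ of them independently according to the weights of this combination. By Hoeffding's inequality and a union bound over $\xi$, with positive probability their mean $\nu$ satisfies $|\hat\mu-\hat\nu|_\infty\le\eta/4$. Then
\[
\Sp_\eta\mu\subset\Sp_{3\eta/4}\nu\subset\Sp_{\eta/2}\mu .
\]
Thus $\Sp_\eta\mu$ is contained in a member of a fixed family of at most $(4D)^n$ sets, each of size at most $D^{3/4}$.

Now choose the $y_j$ independently and uniformly in their ranges. Each $y_j$ lies in a given member with probability at most $ND^{-1/4}=N^{-3}$. The probability that some member contains $9n$ of the points is therefore at most
\[
(4D)^nN^{9n}N^{-27n}=(4N^{-2})^n.
\]
The sum of these bounds over $\eta$ is less than $1$, which gives \eqref{evasive}.

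\emph{Step 2.} Let $B:=(e^{2\pi iy_ky_j/D})_{k,j}$, and let $\eta\in[4N^{-3},1]$ be a power of $2$. We claim that for a small absolute $c>0$
\begin{equation}\label{Bspread}
|v|_1\le1,\quad|v|_\infty\le c\eta^3/\Lambda\qquad\Longrightarrow\qquad\#\{k:|(Bv)_k|>\eta\}\le C\eta^{-2}\Lambda.
\end{equation}
Put $\mu:=\sum_jv_j\delta_{y_j}$, so that $(Bv)_k=\hat\mu(y_k)$. By \eqref{evasive} it suffices to show that $\Gamma:=\Sp_{\eta/2}\mu$ has at most $D^{3/4}$ elements. Suppose that it has more, and put
\[
\mu':=\frac1{\#\Gamma}\sum_{\xi\in\Gamma}\frac{|\hat\mu(\xi)|}{\hat\mu(\xi)}\,\delta_\xi .
\]
Parseval's identity gives $\#\Sp_{\eta/8}\mu'\le64\eta^{-2}D^{1/4}\le D^{3/4}$. So \eqref{evasive} applies to $\mu'$ and $\eta/4$, and we get
\[
\frac\eta2<\frac1{\#\Gamma}\sum_{\xi\in\Gamma}|\hat\mu(\xi)|=\sum_jv_j\widehat{\mu'}(y_j)\le\frac\eta4+C\eta^{-2}\Lambda|v|_\infty .
\]
This is impossible if $c$ is small.

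\emph{Step 3.} Let $\eta$ and $v$ be as in \eqref{spreading}. We may assume that $\eta\ge1/N$, since otherwise the conclusion is trivial. Split $\{1,\dots,N\}$ into at most $9/\eta$ consecutive blocks $J$ with $|v\chi_J|_1\le\eta/4$. Each row of $A$ is the restriction of a row of $B$ to a cyclic interval, and such an interval is a union of blocks and of parts of at most two blocks. Hence
\[
|(Av)_k|\le\frac\eta2+\sum_J|(B(v\chi_J))_k|.
\]
If $|(Av)_k|>\eta$, then one of the terms of the sum exceeds $\eta^2/18$. Apply \eqref{Bspread} to each $v\chi_J$, with a power of $2$ between $\eta^2/36$ and $\eta^2/18$ in place of $\eta$. This is allowed, because $\eta\le1/\Lambda$ and $N$ is large. The number of such $k$ is at most $C\eta^{-5}\Lambda\le\eta^{-8}$.
\end{proof}

\section{Factorization results}

Fix $0<\kappa\le1/32$ and define $p$, $p_0$, $q$ by
\[
\frac1p=1-2\kappa,\qquad\frac1{p_0}=1-\kappa,\qquad q=\frac{16}\kappa .
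\]
In this section the constants depend only on $\kappa$, and $A$ is a spreading matrix. We shall use the inequality $|w|_q\le|w|_\infty^{1-\kappa}|w|_{16}^\kappa$.

\subsection{Martingale transforms and spreading matrices}
The trivial bound in the next lemma, given by (U2), is $C\Lambda$. We improve it by a Calder\'on--Zygmund decomposition of each coordinate.

\begin{lemma}\label{operator}
Let $T$ be a martingale transform, and let $f$ be a $\C^N$-valued function with $|f|_1\le1$. Then $\E|ATf|_\infty\le C\Lambda^{16\kappa}$.
\end{lemma}

\begin{proof}
Put $n:=\Lambda^8$ and $\tau_j:=\inf\{t\ge0:\E_t|f_j|>1/n\}$. If $\tau_j=0$, put $g_j:=0$. Otherwise put $g_j:=\E_{\tau_j}f_j$, with $\E_\infty$ the identity. Since the filtration is dyadic, $|g|_\infty\le2/n$.

The function $T(f_j-g_j)$ vanishes outside $\{\tau_j<\infty\}$, and this set has probability at most $n\E|f_j|$. By H\"older's inequality and $|f_j|\le1$,
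\[
\E|T(f_j-g_j)|\le C\|f_j\|_p\,(n\E|f_j|)^{2\kappa}\le Cn^{2\kappa}\E|f_j|.
\]
Summing over $j$ we get $\E|AT(f-g)|_\infty\le\E|T(f-g)|_1\le C\Lambda^{16\kappa}$.

For every function $\psi\ge0$, Doob's inequality gives
\[
\E(\psi|g|_1)\le\sum_j\E(|f_j|\,\E_{\tau_j}\psi)\le\E\psi^*\le2\|\psi\|_2 .
\]
Hence $\varrho:=\max(2,|g|_1)$ satisfies $\|\varrho\|_2\le4$. By Lemma \ref{splitting}, $Ag=b+w$ with $|b|_\infty\le\varrho/\Lambda$ and $|w|_q\le\Lambda^\kappa\varrho$. Now (U2) yields $\E|Tb|_\infty\le C$ and $\E|Tw|_\infty\le\E|Tw|_q\le C\Lambda^\kappa$.
\end{proof}

\subsection{The factorization theorem}
The norm below is in the spirit of the twisted sums of \cite{EnLiPi75,KaPe79}. We decompose a vector into flat pieces, as in the $J$-method of interpolation. The image of each piece under $A$ is then split into a uniformly small part and a part concentrated on few coordinates.

\begin{theorem}\label{factorization}
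For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. For every spreading $N\times N$ matrix $A$ there are a finite-dimensional space $X$ and elements $x_j\in X$, $x_k^*\in X^*$ such that
\[
\beta_{2,X}\le C_\varepsilon,\qquad|x_j|\le1,\qquad|x_k^*|\le C_\varepsilon(\log N)^\varepsilon,\qquad\langle x_j,x_k^*\rangle=a_{kj}.
\]
\end{theorem}

\begin{proof}
Take $\kappa:=\min(1/32,\varepsilon/146)$.

\emph{Step 1. The levels.} For integers $0\le l\le\log_2N$ put
\[
|v|_{(l)}:=\max\big(2^{-2\kappa l}|v|_1,\ 2^{l/p}|v|_\infty\big).
\]
By H\"older's inequality,
\begin{equation}\label{holder}
|v|_s\le2^{l(1/s-1/p)}|v|_{(l)}\qquad(1\le s\le\infty).
\end{equation}
Call $l$ \emph{low} if $2^l<\Lambda^{32}$, and \emph{high} otherwise. For low $l$ let $E_l$ be the space of pairs $(v,0)\in\C^N\times\C^N$ with the norm $|v|_{(l)}$. For high $l$ let $E_l$ be $\C^N\times\C^N$ with the norm
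\[
|(v,w)|_{E_l}:=\max\big(|v|_{(l)},\ 2^{l/16}|Av-w|_\infty,\ \Lambda^{-1}2^{-2\kappa l}|w|_{16}\big).
\]
For every $l$ and every $v$ there is $w$ such that
\begin{equation}\label{lift}
|(v,w)|_{E_l}=|v|_{(l)}.
\end{equation}
For high $l$ this is Lemma \ref{splitting} with $n=2^l$ and $\varrho=2^{2\kappa l}|v|_{(l)}$, since $2\kappa-1/8\le-1/16$. Moreover, with $M:=\Lambda^{128\kappa}$, for every $l$ we have
\begin{equation}\label{level}
|Av-w|_\infty\le M2^{-2\kappa l}|(v,w)|_{E_l},\qquad|w|_{16}\le\Lambda2^{2\kappa l}|(v,w)|_{E_l}.
\end{equation}
For low $l$ the first bound follows from $|Av|_\infty\le|v|_1$ and $2^{4\kappa l}\le M$.

\emph{Step 2. The space.} Put $K:=\Lambda^{146\kappa}$. Let $X$ be $\C^N\times\C^N$ with the norm
\[
|(v,w)|_X:=\inf\Big\{\Big(\sum_l|(v_l,w_l)|_{E_l}^p\Big)^{1/p}+\frac{|z|_q}K\Big\},
\]
where the infimum is over all representations $(v,w)=\sum_l(v_l,w_l)+(0,z)$ with $(v_l,w_l)\in E_l$. Let $\delta_j$ be the unit vectors of $\C^N$, and define
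\[
x_j:=(\delta_j,0),\qquad\langle(v,w),x_k^*\rangle:=(Av-w)_k .
\]
Then $\langle x_j,x_k^*\rangle=a_{kj}$, and the level $l=0$ shows that $|x_j|\le1$. By \eqref{level}, $|x_k^*|\le CM+K\le C\Lambda^\varepsilon$.

It remains to verify the hypothesis of Lemma \ref{criterion}. Let $T$ be a martingale transform and $|F|_X<1$ pointwise. Write
\[
F=\sum_l(v_l,w_l)+(0,z),\qquad c_l:=|(v_l,w_l)|_{E_l},\qquad\sum_lc_l^p\le1,\qquad|z|_q\le K.
\]
By (U2), $\E|(0,Tz)|_X\le C$.

\emph{Step 3. Rearranging one level.} Fix $l$, and put $V:=Tv_l$, $W:=Tw_l$ and
\[
\gamma_l:=2^{-\kappa l}|V|_{p_0}+2^{l(1/p-1/2)}|V|_2 .
\]
By \eqref{holder} and (U2),
\begin{equation}\label{gamma}
\E\gamma_l^p\le C\,\E c_l^p .
\end{equation}
At each point of the probability space let $V^\#$ be the decreasing rearrangement of the moduli of the coordinates of $V$. Let $V_{l,m}$ be the restriction of $V$ to the coordinates of rank in $[2^m,2^{m+1})$. Then $V=\sum_mV_{l,m}$ and
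\[
|V_{l,m}|_{(m)}\le\alpha_m:=2^{m/p}V^\#(2^m).
\]
Use $V^\#(2^m)\le2^{-m/s}|V|_s$, with $s=p_0$ for $m\ge l$ and with $s=2$ for $m\le l$. Since $1/p-1/2\ge\kappa$, this gives the first of the bounds
\begin{equation}\label{alpha}
\alpha_m\le2^{-\kappa|m-l|}\gamma_l,\qquad\sum_m2^{2\kappa m}\alpha_m=\sum_m2^mV^\#(2^m)\le2|V|_1 .
\end{equation}
By \eqref{lift} choose $W_{l,m}$ with $|(V_{l,m},W_{l,m})|_{E_m}\le\alpha_m$. Then
\[
T(v_l,w_l)=\sum_m(V_{l,m},W_{l,m})+(0,Z_l),
\]
where
\begin{equation}\label{remainder}
Z_l=W-\sum_mW_{l,m}=\sum_m(AV_{l,m}-W_{l,m})-(AV-W).
\end{equation}

\emph{Step 4. The remainder.} We estimate the two expressions in \eqref{remainder} in different norms. For the first one, \eqref{level}, \eqref{alpha} and (U2) give
\[
\E|Z_l|_{16}\le\E|W|_{16}+2\Lambda\,\E|V|_1\le C\Lambda^22^{2\kappa l}.
\]
For the second one, \eqref{level}, \eqref{gamma} and \eqref{alpha} give
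\[
\E\sum_m|AV_{l,m}-W_{l,m}|_\infty\le CM\sum_m2^{-2\kappa m}2^{-\kappa|m-l|}\le CM2^{-\kappa l}.
\]
If $l$ is high, then $\Lambda\le2^{l/32}$, and by (U2)
\[
\E|AV-W|_\infty=\E|T(Av_l-w_l)|_\infty\le C\Lambda2^{-l/16}\le C2^{-\kappa l}.
\]
If $l$ is low, then $W=0$ and $|v_l|_1\le2^{2\kappa l}$, so by Lemma \ref{operator}
\[
\E|AV-W|_\infty\le C\Lambda^{16\kappa}2^{2\kappa l}\le C\Lambda^{16\kappa}M2^{-\kappa l}.
\]
In both cases $\E|Z_l|_\infty\le C\Lambda^{144\kappa}2^{-\kappa l}$. By H\"older's inequality,
\begin{equation}\label{Zq}
\E|Z_l|_q\le(\E|Z_l|_\infty)^{1-\kappa}(\E|Z_l|_{16})^\kappa\le CK2^{-\kappa(1-3\kappa)l}.
\end{equation}

\emph{Step 5. Summation.} For each $m$ the pair $\sum_l(V_{l,m},W_{l,m})$ belongs to $E_m$, and by \eqref{alpha} its norm is at most $\sum_l2^{-\kappa|m-l|}\gamma_l$. Young's convolution inequality therefore gives
\[
|TF|_X\le C\Big(\sum_l\gamma_l^p\Big)^{1/p}+\frac1K\sum_l|Z_l|_q+|(0,Tz)|_X .
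\]
By \eqref{gamma} and \eqref{Zq} the expectation of the right-hand side is at most $C$. Lemma \ref{criterion} completes the proof.
\end{proof}

\section{The divergence results for Fourier series}\label{sec divergence}

\begin{proposition}\label{block}
For every $\varepsilon>0$ there are $c_\varepsilon,C_\varepsilon>0$ with the following property. For all large $N$ there are a space $X_N$ with $\beta_{2,X_N}\le C_\varepsilon$ and an $X_N$-valued trigonometric polynomial $P_N$ such that $\|P_N\|_1\le2$, $\|P_N\|_\infty\le2N^{16}$, and
\[
\max_{N^{16}\le n\le2N^{16}}|S_nP_N(x)|\ge c_\varepsilon(\log N)^{1-\varepsilon}\qquad\text{for every }x\in\T.
\]
\end{proposition}

\begin{proof}
Take $D$, $y_j$ and $A$ from Proposition \ref{random}, and let $X_N$, $x_j$, $x_k^*$ be given by Theorem \ref{factorization}. Put $t_j:=2\pi y_j/D$ and
\[
U:=\sum_{\nu=0}^{3D}\min\Big(\frac\nu D,\,1,\,3-\frac\nu D\Big)e_\nu,\qquad P_N(x):=\frac1N\sum_{j=1}^NU(x-t_j)\,x_j .
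\]
Since $U$ is a sum of two modulated Fej\'er kernels, $\|U\|_1\le2$ and $\|U\|_\infty\le2D$. This gives the bounds for $P_N$. For $D\le n\le2D$, summation by parts yields
\[
\Big|S_nU(z)-\frac{e^{i(n+1)z}}{e^{iz}-1}\Big|=\frac1{D|e^{iz}-1|}\Big|\sum_{\nu=1}^De^{i\nu z}\Big|\le\frac2{D|e^{iz}-1|^2}.
\]

Let $2\pi(k-1)/N\le x<2\pi k/N$ and $n:=D+y_k$. If $j\equiv k-d\pmod N$ with $2\le d\le N/4$, then $x-t_j$ is congruent modulo $2\pi$ to a number
\[
z_d\in\big(2\pi(d-1)/N,\ 2\pi(d+1)/N\big),
\]
and $a_{kj}e^{-int_j}=1$. For all other $j$ we have $a_{kj}=0$. Therefore
\[
\langle S_nP_N(x),x_k^*\rangle=\frac{e^{inx}}N\sum_{2\le d\le N/4}\frac1{1-e^{-iz_d}}+O\Big(\frac{N^2}D\Big).
\]
The imaginary part of $(1-e^{-iz_d})^{-1}$ equals $-\frac12\cot(z_d/2)\le-cN/d$. So the modulus of the left-hand side is at least $c\log N$, and it remains to divide by $|x_k^*|$.
\end{proof}

\begin{theorem}\label{divergence}
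For every $\gamma\in(0,1)$ there is a separable UMD space $X$ for which the following assertions hold.
\begin{itemize}
\item[(i)] There is $f\in L(\log L)^\gamma(\T;X)$ such that $\sup_n|S_nf(x)|_X=\infty$ for every $x\in\T$.
\item[(ii)] There is $g\in L^1(\T;X)$ such that $\limsup_{n\to\infty}|S_ng(x)|_X/(\log n)^\gamma=\infty$ for every $x\in\T$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\varepsilon:=(1-\gamma)/3$ and $N_\nu:=2^{2^\nu}$, where $\nu$ runs over all sufficiently large integers. Let $X$ be the $\ell^2$-sum of the spaces $X_{N_\nu}$ from Proposition \ref{block}. By (U1) it is a UMD space. Regard $P_{N_\nu}$ as a function with values in the $\nu$-th summand, and put
\[
f:=\sum_\nu2^{-(\gamma+\varepsilon)\nu}P_{N_\nu},\qquad g:=\sum_\nu\nu^{-2}P_{N_\nu}.
\]
The bounds on $\|P_{N_\nu}\|_1$ and $\|P_{N_\nu}\|_\infty$ show that the Luxemburg norm of $P_{N_\nu}$ in $L(\log L)^\gamma$ is at most $C2^{\gamma\nu}$. Hence $f\in L(\log L)^\gamma(\T;X)$ and $g\in L^1(\T;X)$.

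Fix $x$ and $\nu$. Projecting onto the $\nu$-th summand we find $n\in[N_\nu^{16},2N_\nu^{16}]$ with
\[
|S_nf(x)|\ge c\,2^{(1-\gamma-2\varepsilon)\nu}=c\,2^{\varepsilon\nu},\qquad|S_ng(x)|\ge c\,\nu^{-2}2^{(1-\varepsilon)\nu}.
\]
Since $\log n\le C2^\nu$, both assertions follow.
\end{proof}

\begin{remark}
In any Banach space $|S_ng(x)|=o(\log n)$ at every Lebesgue point of $g\in L^1$, by the classical estimate of the Dirichlet kernel. Thus the range of $\gamma$ in (ii) is optimal. The space $X$ depends on $\gamma$, and we do not know whether one UMD space can serve for all $\gamma<1$.
\end{remark}

\section{The convergence results for Fourier series}\label{sec convergence}

In this section $X$ is a UMD space, $q$ is as in (U3), and the constants depend only on $X$. By a \emph{dyadic system} we mean a family
\[
\cD_{a,\tau}:=\{a2^j([0,1)+m)+\tau:\ j,m\in\ZZ\},\qquad a>0,\ \tau\in\R.
\]
In the first two subsections we fix such a system $\cD$ and a function $f\in L^1(\R;X)$ with $\|f\|_\infty\le1$. For an interval $I$ we write
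\[
f_I(\xi):=\frac1{|I|}\int_If\,e_{-\xi}\qquad(\xi\in\R),
\]
and we use the same notation for other functions.

\subsection{The covering theorem}
The proof starts with an energy increment of the kind used for weak regularity lemmas \cite{FrKa99}. It replaces $f$ locally by a quasi-periodic function with few generators.

\begin{theorem}\label{covering}
There is $Q=Q(X)$ with the following property. For every $0<\lambda\le1/2$ there is a countable family $\cT_\lambda\subset\cD\times\R$ such that
\[
\sum_{(I,\zeta)\in\cT_\lambda}|I|\le\lambda^{-Q}\|f\|_1,
\]
and whenever $J\in\cD$ and $|f_J(\xi)|>\lambda$, some $(I,\zeta)\in\cT_\lambda$ satisfies $J\subset I$ and $|\xi-\zeta||J|\le\lambda^{-Q}$.
\end{theorem}

\begin{proof}
An equivalent renorming only changes $Q$, so we use the norm from (U4). Let $\Theta(u)\in X$ be a subgradient of $\phi$ at $u\in X^*$. Then $|\Theta(u)|=|u|^{\rho-1}$, and for some $C_0\ge1$
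\begin{equation}\label{smooth}
0\le\phi(u+v)-\phi(u)-\re\langle\Theta(u),v\rangle\le C_0|v|^\rho.
\end{equation}
It follows that $\re\langle\Theta(u')-\Theta(u),v\rangle\le C_0|u'-u+v|^\rho$. Taking the supremum over $|v|=|u'-u|$ we get
\begin{equation}\label{Holder}
|\Theta(u')-\Theta(u)|\le C|u'-u|^{\rho-1}.
\end{equation}
Put $\epsilon:=\lambda/12$, define $\eta$ by $C_0\eta^{\rho-1}=\epsilon/2$, and let $n:=\lceil4/(\eta\epsilon)\rceil\le\lambda^{-C}$.

\emph{Step 1. Local approximation.} We construct \emph{nodes} $(L,g)$, where $L\in\cD$ and
\[
g=\eta\sum_{\nu=1}^ke_{-\xi_\nu}\otimes u_\nu,\qquad u_\nu\in X^*,\quad|u_\nu|\le1 .
\]
The number $k$ is the \emph{order} of the node. The first nodes are $(R,0)$, where $R$ runs over the maximal dyadic intervals with $\int_R|f|>\lambda|R|$. Their total length is at most $\|f\|_1/\lambda$.

Given a node $(L,g)$, consider the maximal dyadic $I\subset L$ such that $|(f-\Theta(g))_I(\xi)|>\epsilon$ for some $\xi$. For each of them choose such a $\xi$ and a unit vector $u$ with $\re\langle(f-\Theta(g))_I(\xi),u\rangle>\epsilon$. The \emph{children} of $(L,g)$ are the pairs $(I,g')$ with $g':=g+\eta\,e_{-\xi}\otimes u$. When the order reaches $n$ we restart, that is, we replace $g'$ by $0$.

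The function $H(g):=\phi(g)-\re\langle f,g\rangle+1$ is nonnegative, since $\|f\|_\infty\le1$. By \eqref{smooth}, before a restart,
\[
\int_IH(g')\le\int_IH(g)-\frac{\eta\epsilon}2|I|.
\]
Let $m_k$ be the total length of the $k$-th generation below a node $(R,0)$. Summing the last inequality we obtain $\frac{\eta\epsilon}2(m_1+\dots+m_n)\le|R|$. Since $m_k$ is nonincreasing, $m_n\le|R|/2$. Consequently,
\begin{equation}\label{nodes}
\sum_{(L,g)}|L|\le2n\|f\|_1/\lambda\le\lambda^{-C}\|f\|_1 .
\end{equation}

Let $|f_J(\xi)|>\lambda$. Then $J$ lies in one of the first intervals $R$. The lengths at least halve between restarts, so there is a node $(L,g)$ with $J\subset L$ such that no child of it contains $J$. For this node
\begin{equation}\label{approx}
\sup_{\gamma\in\R}|f_I(\gamma)-\Theta(g)_I(\gamma)|\le\epsilon\qquad(I\in\cD,\ J\subset I\subset L).
\end{equation}

\emph{Step 2. Critical lengths.} Fix a node $(L,g)$. We have $\Theta(g(t))=\Psi(\xi_1t,\dots,\xi_kt)$, where
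\[
\Psi(\theta):=\Theta\Big(\eta\sum_\nu e^{-i\theta_\nu}u_\nu\Big)\qquad(\theta\in\T^k)
\]
is bounded by $n$. By \eqref{Holder}, the Fej\'er mean of $\Psi$ of order $d$ in each variable differs from $\Psi$ by at most $C(nd^{-1/2})^{\rho-1}$. This is at most $\epsilon$ for some $d\le\lambda^{-C}$. Hence $\Theta(g)$ is uniformly within $\epsilon$ of a function
\[
P=\sum_{\gamma\in\Gamma}e_\gamma\otimes a_\gamma,\qquad\Gamma:=\Big\{\sum_\nu m_\nu\xi_\nu:\ m_\nu\in\ZZ,\ |m_\nu|\le d\Big\},
\]
with $\sum|a_\gamma|\le n(2d+1)^n$. Put $B:=4n(2d+1)^n/\epsilon$, and note that $\log B\le\lambda^{-C}$. Call a length $\ell$ of intervals in $\cD$ \emph{critical} if $B^{-1}\le|\gamma-\gamma'|\ell\le B$ for some $\gamma,\gamma'\in\Gamma$.

Suppose that $\Gamma-\Gamma$ contains $m$ positive numbers, each at least twice the preceding one. Their $2^m$ subset sums are distinct, so $2^m\le(4dm+1)^n$ and $m\le\lambda^{-C}$. Thus $\Gamma-\Gamma$ meets at most $\lambda^{-C}$ of the intervals $[2^j,2^{j+1})$, and there are at most $\lambda^{-C}$ critical lengths. Call a length \emph{special} if it is critical, or half of a critical length, or equal to $|L|$.

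\emph{Step 3. Passing to a special length.} Let $J$, $\xi$ and $(L,g)$ be as in \eqref{approx}. We claim that there are $I\in\cD$ of special length and $\gamma\in\R$ with
\begin{equation}\label{claim}
J\subset I\subset L,\qquad|f_I(\gamma)|\ge\lambda/2,\qquad|\xi-\gamma||J|\le6/\lambda.
\end{equation}
If $|J|$ is critical, take $I=J$ and $\gamma=\xi$. Otherwise let $I$ be the largest dyadic interval between $J$ and $L$ such that no length in $[|J|,|I|]$ is critical. Then $|I|$ is special. Let $\gamma$ be a point of $\Gamma$ closest to $\xi$. Every $\gamma'\in\Gamma$ is either \emph{near}, that is $|\gamma'-\gamma||I|<1/B$, or \emph{far}, that is $|\gamma'-\gamma||J|>B$.

Fix $t_0\in J$ and put $a:=\sum_{\gamma'\text{ near}}e_{\gamma'-\gamma}(t_0)a_{\gamma'}$. For near $\gamma'$ the function $e_{\gamma'-\gamma}$ differs from its value at $t_0$ by at most $1/B$ on $I$. For far $\gamma'$ we have $|\gamma'-\xi|\ge|\gamma'-\gamma|/2$, so the means of $e_{\gamma'-\xi}$ over $J$ and of $e_{\gamma'-\gamma}$ over $I$ are at most $4/B$ in modulus. Let $\omega$ be the mean of $e_{\gamma-\xi}$ over $J$. Then $|P_J(\xi)-\omega a|\le\epsilon$ and $|P_I(\gamma)-a|\le\epsilon$, and by \eqref{approx}
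\[
|f_J(\xi)-\omega a|\le3\epsilon,\qquad|f_I(\gamma)-a|\le3\epsilon.
\]
Hence $|\omega||a|\ge3\lambda/4$ and $|a|\le2$. Since $|\omega|\le\min\big(1,\,2/(|\xi-\gamma||J|)\big)$, we obtain \eqref{claim}.

\emph{Step 4. One interval.} For every $I$ the function $|f_I(\cdot)|$ is Lipschitz with constant $|I|$, and $\int_\R|f_I(\gamma)|^q\ud\gamma\le C/|I|$ by (U3). So a maximal $|I|^{-1}$-separated subset $Z_I$ of $\{\gamma:|f_I(\gamma)|\ge\lambda/2\}$ has at most $C\lambda^{-q-1}$ points.

Let $\cT_\lambda$ consist of all pairs $(I,\zeta)$ such that $\zeta\in Z_I$ and, for some node $(L,g)$, the interval $I\subset L$ has special length. The bound on the total length follows from \eqref{nodes} and Step 2. The covering property follows from \eqref{claim}.
\end{proof}

\subsection{The dyadic model}
We now combine exponential integrability at one frequency with a count of the relevant frequencies, as Carleson and Hunt did. For $J\in\cD$ let $J_-$ and $J_+$ be its left and right halves, and put
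\[
h_J:=\chi_{J_-}-\chi_{J_+},\qquad\sigma_J:=h_{J_+}-h_{J_-},
\]
\[
d_J(\xi):=\tfrac12\big(f_{J_-}(\xi)-f_{J_+}(\xi)\big),\qquad\mu_J(\xi):=\max_\pm|f_{J_\pm}(\xi)|.
\]
Thus $d_J(\xi)$ is a Haar coefficient of $fe_{-\xi}$, and both $|d_J(\xi)|$ and $|f_J(\xi)|$ are at most $\mu_J(\xi)$. A \emph{chain through $x$} is a finite set of dyadic intervals which contain $x$ and have consecutive lengths. Define
\[
C_\cD f(x):=\sup\Big\{\Big|\sum_{J\in\mathbf c}\sigma_J(x)d_J(\xi)\Big|:\ \xi\in\R,\ \mathbf c\text{ a chain through }x\Big\}.
\]
Since $|\sigma_J|=|h_J|$, the sums $\sum\pm\sigma_Jx_J$ and $\sum\pm h_Jx_J$ with independent random signs have the same distribution at each point. Two applications of (U1) give
\begin{equation}\label{shift}
\Big\|\sum_J\sigma_Jx_J\Big\|_2\le C\Big\|\sum_Jh_Jx_J\Big\|_2 .
\end{equation}

\begin{lemma}\label{one frequency}
Let $I\in\cD$, $\zeta\in\R$ and $0<\lambda\le1$. Let $Y_{I,\zeta}(x)$ be the supremum of $|\sum_{J\in\mathbf c}\sigma_J(x)d_J(\zeta)|$ over the chains $\mathbf c$ through $x$ whose members satisfy $J\subset I$ and $\mu_J(\zeta)\le2\lambda$. Then
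\[
|\{Y_{I,\zeta}>t\lambda\}|\le C\lambda^{-q}e^{-t/C}|I|\qquad(t>0).
\]
\end{lemma}

\begin{proof}
We omit the argument $\zeta$. We build a family $\cS$, starting with the maximal dyadic $S\subset I$ such that $\mu_S\le2\lambda$. For $S\in\cS$ let $\cE(S)$ consist of the maximal dyadic $J\subset S$ with $\mu_J>4\lambda$. Let $\cR(S)$ consist of the dyadic $J\subset S$ which are contained in no member of $\cE(S)$. Inside each member of $\cE(S)$ we add to $\cS$ the maximal dyadic intervals $S'$ with $\mu_{S'}\le2\lambda$. Each chain in the definition of $Y_{I,\zeta}$ is contained in one family $\cR(S)$, namely for the smallest $S\in\cS$ containing its largest member.

The families $\cR(S)\cup\cE(S)$ are pairwise disjoint. Put $\Delta_S:=\sum h_Jd_J$, with the sum over $J\in\cR(S)\cup\cE(S)$. These are disjoint blocks of the Haar expansion of $\chi_Ife_{-\zeta}$. By (U1) and the cotype $q$ of $L^q(\R;X)$, we have $\sum_S\|\Delta_S\|_q^q\le C|I|$. On each half $J_\pm$ of an interval $J\in\cE(S)$ we have $\Delta_S=f_{J_\pm}-f_S$, so $|\Delta_S|>2\lambda$ on one of the halves. Hence
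\[
\sum_{S\in\cS}|S|\le|I|+\sum_{S\in\cS}\sum_{J\in\cE(S)}|J|\le C\lambda^{-q}|I|.
\]

Fix $S$. For each dyadic $J_0\subset S$, the sum of $h_Jd_J$ over $J\in\cR(S)$, $J\subset J_0$, stopped at any generation, telescopes and is bounded by $8\lambda$. By \eqref{shift}, the corresponding sum of $\sigma_Jd_J$ has $L^2$-norm at most $C\lambda|J_0|^{1/2}$. Also $|d_J|\le4\lambda$ on $\cR(S)$. Thus the partial sums of $\sum_{J\in\cR(S)}\sigma_Jd_J$, taken by generations, form a martingale with BMO norm at most $C\lambda$. By the John--Nirenberg inequality its maximal function exceeds $t\lambda/2$ on a set of measure at most $Ce^{-t/C}|S|$. It remains to sum over $S$.
\end{proof}

For $\alpha\in\{1/2,1/4,\dots\}$ let $\Omega_\alpha$ be the union of all intervals on which the mean of $|f|$ exceeds $\alpha/2$, and let $\Omega_1:=\emptyset$. These sets do not depend on $\cD$, and $|\Omega_\alpha|\le C\|f\|_1/\alpha$.

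\begin{proposition}\label{dyadic}
For $\alpha\in\{1,1/2,1/4,\dots\}$ we have
\[
\int_{\R\setminus\Omega_\alpha}\big(C_\cD f-C\alpha\log(e/\alpha)\big)_+\le C\|f\|_1 .
\]
\end{proposition}

\begin{proof}
Let $x\notin\Omega_\alpha$ and $\xi\in\R$, and let $\mathbf c$ be a chain through $x$. Then $\mu_J(\xi)\le\alpha$ for $J\in\mathbf c$. For $\lambda\in\{\alpha,\alpha/2,\dots\}$ let $\mathbf c_\lambda$ consist of those $J\in\mathbf c$ for which
\[
\lambda/2<\max\{\mu_{J'}(\xi):\ J'\in\mathbf c,\ J'\supset J\}\le\lambda.
\]
The members of $\mathbf c$ which belong to no $\mathbf c_\lambda$ have $d_J(\xi)=0$.

A nonempty $\mathbf c_\lambda$ is a chain, and its largest member $J_0$ satisfies $\mu_{J_0}(\xi)>\lambda/2$. Apply Theorem \ref{covering} to a half of $J_0$. We find $(I,\zeta)\in\cT_{\lambda/2}$ such that $J_0$ lies in the dyadic parent $\widehat I$ of $I$, and $|\xi-\zeta||J_0|\le2(2/\lambda)^Q$. Remove the $C\log(e/\lambda)$ largest members of $\mathbf c_\lambda$; each of them contributes at most $\lambda$. The remaining ones satisfy $|\xi-\zeta||J|\le\lambda$, and
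\[
|f_{J_\pm}(\xi)-e_{\zeta-\xi}(x)f_{J_\pm}(\zeta)|\le|\xi-\zeta||J|.
\]
So they have $\mu_J(\zeta)\le2\lambda$, and the errors on the right sum to at most $2\lambda$. Consequently,
\[
\Big|\sum_{J\in\mathbf c_\lambda}\sigma_J(x)d_J(\xi)\Big|\le C\lambda\log(e/\lambda)+Y_\lambda(x),\qquad Y_\lambda:=\sup_{(I,\zeta)\in\cT_{\lambda/2}}Y_{\widehat I,\zeta}.
\]
By Theorem \ref{covering} and Lemma \ref{one frequency}, $|\{Y_\lambda>t\lambda\}|\le C\lambda^{-q-Q}e^{-t/C}\|f\|_1$. Hence, if $C_1$ is large enough,
\[
\int_\R\big(Y_\lambda-C_1\lambda\log(e/\lambda)\big)_+\le C\lambda\|f\|_1 .
\]
Summing over $\lambda\le\alpha$ gives the assertion.
\end{proof}

\subsection{The endpoint theorem}

\begin{theorem}\label{convergence}
Let $X$ be a UMD space. Then the following assertions hold.
\begin{itemize}
\item[(i)] For every nonzero $f\in L^\infty(\T;X)$,
\[
\|S^*f\|_{1,\infty}\le C\|f\|_1\log\frac{e\|f\|_\infty}{\|f\|_1}.
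\]
\item[(ii)] For every $f\in L\log L\log_3L(\T;X)$ we have $S_nf\to f$ almost everywhere.
\end{itemize}
\end{theorem}

\begin{proof}
(i) We pass to the dyadic model by Petermichl's averaging \cite{Pe00}. Let $\|f\|_\infty=1$, and let $\tilde f$ be the periodic extension of $f$ multiplied by $\chi_{[-2\pi,2\pi]}$. Put
\[
\psi(z):=\int_\R\sigma_{[0,1)}(u+z)h_{[0,1)}(u)\ud u.
\]
This function is odd, Lipschitz and supported in $[-1,1]$, and
\[
\int_0^1\psi=\int_0^1\sigma_{[0,1)}(u)\min(u,1-u)\ud u=\frac18 .
\]
Let $t=a2^{-j}$ with $j\ge0$. The mean over $\tau\in[0,a)$ of $t^{-1}\sum\sigma_J(x)h_J(y)$, where $J$ runs over the intervals of length $t$ in $\cD_{a,\tau}$, equals $t^{-1}\psi((x-y)/t)$. Sum over $0\le j<m$ and integrate over $a\in[1,2)$ against $\ud a/a$. This produces the kernel $K_m(x-y)$, where
\[
K_m(z):=\int_{2^{1-m}}^2\psi\Big(\frac zt\Big)\frac{\ud t}{t^2}=\frac1z\int_{|z|/2}^{2^{m-1}|z|}\psi(u)\ud u.
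\]
Therefore, for all $m$ and $\xi$,
\[
\Big|\int_\R\tilde f(y)e_{-\xi}(y)K_m(x-y)\ud y\Big|\le G(x):=\int_1^2\frac1a\int_0^aC_{\cD_{a,\tau}}\tilde f(x)\ud\tau\,\frac{\ud a}a .
\]
We have $|K_m(z)|\le C/|z|$ and $K_m(z)\to\varphi(z)/(8z)$, where $\varphi(z):=8\int_{|z|/2}^\infty\psi$ is Lipschitz, supported in $[-2,2]$, and $\varphi(0)=1$. Use the last estimate with $\xi=\pm(n+1/2)$. By dominated convergence,
\[
\Big|\int_\R\tilde f(x-z)\sin\big((n+\tfrac12)z\big)\frac{\varphi(z)}z\ud z\Big|\le8G(x).
\]
Since $1/\sin(z/2)-2\varphi(z)/z$ is bounded on $[-\pi,\pi]$, it follows that $S^*f\le C\|f\|_1+CG$ on $[-\pi,\pi]$. By Proposition \ref{dyadic} and Jensen's inequality, there is $C_1$ such that
\begin{equation}\label{excess}
\int_{[-\pi,\pi]\setminus\Omega_\alpha}\big(S^*f-C_1\alpha\log(e/\alpha)\big)_+\le C\|f\|_1
\end{equation}
for every $\alpha\in[\|f\|_1,1]$ which is a power of $2$.

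Put $\ell:=\log(e/\|f\|_1)$. We must show that $t\,|\{S^*f>t\}|\le C\ell\|f\|_1$, and we may assume that $t\ge4C_1\ell\|f\|_1$. Let $\alpha$ be the largest power of $2$ not exceeding $\min(1,t/(2C_1\ell))$. Then $\alpha\ge\|f\|_1$ and $C_1\alpha\log(e/\alpha)\le t/2$. Moreover, $|\Omega_\alpha|\le C\ell\|f\|_1/t$, because $\Omega_1$ is empty. Now \eqref{excess} and Chebyshev's inequality give (i).

(ii) If $f$ is bounded, apply (i) to the differences between $f$ and its Fej\'er means. They are uniformly bounded and tend to $0$ in $L^1$, so $S_nf\to f$ almost everywhere.

In general we use the extrapolation of \cite{An96,AdR02}. Let $b_k:=\exp(2^k)$, $f_k:=f\chi_{\{b_k<|f|\le b_{k+1}\}}$ and $\delta_k:=\|f_k\|_1$. The function $\delta\mapsto\delta\log(eb_{k+1}/\delta)$ increases on $(0,b_{k+1}]$. Considering separately the cases $\delta_k\ge1/b_{k+1}$ and $\delta_k<1/b_{k+1}$, we get from (i)
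\[
\|S^*f_k\|_{1,\infty}\le C2^k(\delta_k+1/b_{k+1}).
\]
The assumption on $f$ now shows that $\sum_k\log(k+2)\|S^*f_k\|_{1,\infty}<\infty$. By \eqref{logconvex}, $S^*\big(\sum_{k\ge m}f_k\big)\to0$ in measure as $m\to\infty$. Since $f-\sum_{k\ge m}f_k$ is bounded, (ii) follows.
\end{proof}

\begin{remark}
By Proposition \ref{block}, the logarithm in (i) cannot be replaced by a fixed smaller power of it for all UMD spaces.
\end{remark}

\section{Applications}\label{sec app}

We return to the representation of a periodic multiplier by its series. For $m:\ZZ\to\cL(X,Y)$ consider the formula
\begin{equation}\label{series}
m(\Delta)f(x)=\lim_{n\to\infty}\sum_{|k|\le n}e^{ikx}m(k)\hat f(k)\qquad\text{for almost every }x\in\T.
\end{equation}
The following result extends the pointwise part of \cite[Corollary 5.2]{KrSa23} and shows how far it can go.

\begin{corollary}\label{multipliers}
Let $\Phi$ be a Banach function space over $\T$.
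\begin{itemize}
\item[(i)] If $\Phi\subset L\log L\log_3L$, then \eqref{series} holds whenever $Y$ is a UMD space and $m(\Delta)f\in\Phi(\T;Y)$.
\item[(ii)] If $\Phi\supset L(\log L)^\gamma$ for some $\gamma<1$, then there are a UMD space $X=Y$ and $f\in\Phi(\T;X)$ for which the limit in \eqref{series}, with $m\equiv I$, exists at no point.
\item[(iii)] Let $Y$ be a UMD space, and suppose that the norm of $m(\Delta)$ from $L^p(\T;X)$ to $L^p(\T;Y)$ is at most $C/(p-1)$ for $1<p\le2$. Then \eqref{series} holds for all $f\in L(\log L)^\gamma(\T;X)$ with $\gamma>2$.
\end{itemize}
\end{corollary}

\begin{proof}
The statements (i) and (ii) follow from Theorems \ref{convergence} and \ref{divergence}. For (iii) we use Yano's argument \cite{Ya51}. The bounded part of $f$ is mapped into $L^2$, so it suffices to consider $f=\sum_{k\ge1}f\chi_{F_k}$, where $F_k:=\{e^{k-1}<|f|\le e^k\}$. Let $p_k:=1+1/k$. The embedding $L^{p_k}\subset L(\log L)^{\gamma-1}$ has norm at most $Ck^{\gamma-1}$. Hence
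\[
\|m(\Delta)(f\chi_{F_k})\|_{L(\log L)^{\gamma-1}}\le Ck^\gamma e^k|F_k|^{1/p_k}\le Ck^\gamma\big(e^k|F_k|+e^{-k}\big).
\]
These numbers are summable. Since $\gamma-1>1$, (i) applies.
\end{proof}

\begin{remark}
The norm condition in (iii) holds when $m(\Delta)$ is a Calder\'on--Zygmund operator, by the weak type $(1,1)$ estimate and interpolation. This is the type of operator through which maximal $L^p$-regularity of periodic problems is extrapolated in \cite[Sections 5 and 6]{KrSa23}.
\end{remark}

\end{document}
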